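\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cf}{{\it cf.}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Curvature-free stability of tori without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative stability theorem for the Hopf conjecture.
By the work of Burago and Ivanov, a Riemannian torus is flat as soon as all the geodesics of its universal cover are minimizing.
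We show that if these geodesics only minimize up to a length equal to $L$ times the diameter, then the torus is close to a flat one in the Gromov--Hausdorff sense, with an error decaying like an explicit power of~$L$.
No bound on the curvature, the volume or the systole is required, and the constants involve nothing but the dimension.
\end{abstract}

\maketitle

\section{Introduction}

Flat metrics are singled out among all the Riemannian metrics of a torus by several one-sided conditions.
Each of these rigidity theorems raises a stability problem: is a torus which almost satisfies the condition almost flat?
The main instances are the following:
\begin{enumerate}
\item a torus with nonnegative Ricci curvature is flat by Bochner's theorem, and this statement is stable, \cf~\cite{Co97};
\item a torus with nonnegative scalar curvature is flat, and stable versions hold under additional assumptions, see for instance~\cite{HKMPR};
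\item a torus with nonpositive sectional curvature is flat, and almost nonpositively curved manifolds are described in~\cite{FY91} in the presence of a lower curvature bound;
\item\label{it:hopf} a torus without conjugate points is flat. This is due to E.~Hopf \cite{Ho48} in dimension two, and it was known as the Hopf conjecture in higher dimension until D.~Burago and S.~Ivanov proved it~\cite{BI94}.
\end{enumerate}

Statement~\eqref{it:hopf} is the only one that does not refer to curvature.
M.~Bialy~\cite{Bi15} obtained an effective form of it for conformally flat tori, as a bound on the measure of the set of minimal orbits, and asked for quantitative versions of the Burago--Ivanov theorem for general metrics.

\medskip

The hypothesis of~\eqref{it:hopf} says exactly that the universal cover~$\tilde M$ has infinite injectivity radius.
One is thus led to ask whether a torus must be close to a flat one when $\inj\tilde M$ is merely large compared to~$\diam M$.
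We show that it must, without any further assumption.

\begin{theorem}\label{theo:main}
Let $n\ge2$. There are positive constants $C_n$ and~$\alpha_n$ with the following property.
Every Riemannian $n$-torus~$M$ admits a homotopy equivalence $F:M\to M_0$ onto a flat torus such that
\[
\big|d_M(x,y)-d_{M_0}(F(x),F(y))\big|\le C_n\left(\frac{\diam M}{\inj\tilde M}\right)^{\alpha_n}\diam M
\]
for all $x,y\in M$. In particular, the Gromov--Hausdorff distance between $M$ and~$M_0$ satisfies the same bound.

The value $\alpha_n=\frac1{3n^2}$ is admissible.
\end{theorem}

The Burago--Ivanov theorem is the case $\inj\tilde M=\infty$.
In view of Klingenberg's lemma, Theorem~\ref{theo:main} also says that a torus of diameter~$1$ lying at distance at least~$\varepsilon$ from all flat tori contains either a geodesic segment with conjugate endpoints or a contractible closed geodesic, of length at most a dimensional constant times~$\varepsilon^{-3n^2}$.
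We know of no earlier estimate of this kind for general metrics, even a qualitative one.
The proof applies to all closed $n$-manifolds with fundamental group~$\Z^n$ and to all homotopy types of flat manifolds, see Theorem~\ref{theo:final} and Corollary~\ref{coro:flat}.

\medskip

Two difficulties should be pointed out.
First, the tori under consideration may collapse, and nothing bounds \emph{a priori} their volume or the number of small balls needed to cover them. No compactness theorem is therefore available.
Second, the argument of~\cite{BI94} is an integration against the Liouville measure. It says nothing about regions of small relative volume, and such regions may well govern the distances.

\medskip

Our starting point is the strategy introduced by B.~Kloeckner and S.~Sabourau~\cite{KS20} to obstruct mixed curvature bounds on tori.
Their local geometric input is also valid on a finite range of scales only. To confront it with the large-scale geometry of~$\Z^n$, they unwrap the very short loops in a balanced finite cover of comparable diameter, on which the displacement function is compared to the stable norm with constants independent of the metric.
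We follow this plan, but we construct the cover in another way, from the injectivity radius hypothesis.
The resulting uniform bounded distance theorem lets us run the Burago--Ivanov argument in finite time. This shows that the stable norm is almost Euclidean and that most geodesics are almost straight.
To pass from most geodesics to all pairs of points, we use degree theory in place of a volume bound: any $n$ independent homotopy classes of moderate length sweep out the whole torus.
Choosing these classes almost parallel reduces the computation of distances to that of finitely many calibrating functions, and a second degree argument shows that these functions are almost linear everywhere.

\medskip

Along the way, we record a bound on the measure of the minimal geodesics, in the spirit of~\cite{Bi15} but valid for every metric.
Let $\mu$ be the Liouville probability measure on the unit tangent bundle~$UM$, and let $\mathcal M\subset UM$ be the set of vectors tangent to geodesics whose lifts to~$\tilde M$ are globally minimizing.

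\begin{theorem}\label{theo:measure}
Let $M$ be a Riemannian torus and $\mathcal A:M\to H_1(M;\R)/H_1(M;\Z)$ be its Abel--Jacobi map, obtained by integrating harmonic one-forms.
For some Euclidean norm on~$H_1(M;\R)$, we have
\[
\mu(\mathcal M)\le1-\frac12\int_{UM}\big(|d\mathcal A(v)|-1\big)^2\,d\mu(v).
\]
The integral is positive unless $M$ is flat.
\end{theorem}

This second result is a direct quantitative reading of~\cite{BI94}, and is much easier than the first.
Both concern minimality in the universal cover. We make no claim about tori of which only the conjugate radius is large.
The constant~$C_n$ is effective, although we do not compute it. The exponent~$\alpha_n$ is most likely far from optimal, \cf~Remark~\ref{rem:exp}.

\section{Sweepouts and balanced covers}\label{sec:sweep}

In this section, we sweep out the manifold by broken geodesics and use this to construct a finite cover of bounded diameter without short loops.

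\begin{definition}\label{def:setting}
Throughout the article, $M$ is a closed connected Riemannian manifold of dimension $n\ge2$ whose fundamental group~$\Gamma$ is isomorphic to~$\Z^n$. We rescale it so that $\diam M=1$.
We denote by~$X$ its universal cover, write the action of~$\Gamma$ on~$X$ additively, and set $V=\Gamma\otimes\R=H_1(M;\R)$.

Since $\Gamma$ is abelian, the function $x\mapsto d(x,x+\gamma)$ is $\Gamma$-invariant. The \emph{maximal displacement} and the \emph{stable norm} of $\gamma\in\Gamma$ are
\[
\delta(\gamma)=\max_{x\in X}d(x,x+\gamma)\qquad\mbox{and}\qquad\|\gamma\|=\lim_{k\to\infty}\frac{\delta(k\gamma)}k .
\]
The function~$\delta$ is symmetric and subadditive, and $\|\cdot\|$ extends to a norm on~$V$.
Every orbit being $1$-dense, we have
\begin{equation}\label{eq:delta}
\|\gamma\|\le d(x,x+\gamma)\le\delta(\gamma)\le d(x,x+\gamma)+2
\end{equation}
for every $x\in X$.
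\end{definition}

Except in the proof of Theorem~\ref{theo:measure}, we fix a real number~$L$ such that
\begin{equation}\label{eq:L}
L_n\le L<\inj X,
\end{equation}
where $L_n$ is a large constant depending only on~$n$.
Thus, every geodesic segment of~$X$ of length at most~$L$ is minimizing. Two points $x,y$ at distance at most~$L$ are joined by a unique minimizing segment~$[x,y]$, which depends continuously on them.
The letters $C$ and~$c$ stand for positive constants depending only on~$n$, whose values may change from line to line.

\begin{lemma}\label{lem:onto}
Let $\Gamma'$ be a finite index subgroup of~$\Gamma$ and $s:V\to X$ be a continuous $\Gamma'$-equivariant map.
Then $s$ is onto, and so is every continuous $\Gamma$-equivariant map $\varphi:X\to V$.
\end{lemma}

\begin{proof}
Such a map~$\varphi$ exists because $V/\Gamma$ is a classifying space for~$\Gamma$.
The composition $\varphi\circ s$ induces a self-map of the torus~$V/\Gamma'$ which is homotopic to the identity by linear interpolation. In particular, $\varphi$ is onto.
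Furthermore, the map $V/\Gamma'\to X/\Gamma'$ induced by~$s$ is nonzero on $H_n(\,\cdot\,;\Z_2)$.
As $X/\Gamma'$ is a closed connected $n$-manifold, this map is onto, and so is~$s$ by equivariance.
\end{proof}

\begin{lemma}\label{lem:sweep}
Let $\gamma_1,\dots,\gamma_n\in\Gamma$ be linearly independent, with $\delta(\gamma_i)\le L$, and let $\Gamma'$ be the subgroup they generate.
For all $x,y\in X$, there are points $x=x_0,x_1,\dots,x_n$ such that
\[
x_i\in[x_{i-1},x_{i-1}+\gamma_i]\qquad\mbox{and}\qquad x_n\in y+\Gamma'.
\]
\end{lemma}

\begin{proof}
For $z\in X$, let $t\mapsto h^i_t(z)$ be the constant speed parametrization of $[z,z+\gamma_i]$ by~$[0,1]$.
Extend it to~$\R$ by setting $h^i_{t+k}(z)=h^i_t(z)+k\gamma_i$ for $k\in\Z$.
The map $(t,z)\mapsto h^i_t(z)$ is continuous, and each~$h^i_t$ commutes with~$\Gamma$.
Hence
\[
s\Big(\sum_it_i\gamma_i\Big)=h^n_{t_n}\circ\dots\circ h^1_{t_1}(x)
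\]
defines a continuous $\Gamma'$-equivariant map from~$V$ to~$X$.
By Lemma~\ref{lem:onto}, it takes the value~$y$ for some~$(t_i)$.
Replacing each~$t_i$ by its fractional part changes this value by an element of~$\Gamma'$, and we can take $x_i=h^i_{t_i}(x_{i-1})$.
\end{proof}

We can now construct the balanced cover.

\begin{proposition}\label{prop:cover}
There is a basis $e_1,\dots,e_n$ of~$V$, made of elements of~$\Gamma$, with the following properties.
Denote by~$\Gamma_0$ the subgroup it generates and by~$|\cdot|_\infty$ the associated sup-norm. Then
\begin{enumerate}
\item $\diam(X/\Gamma_0)\le5n$;
\item $|z|_\infty\le\|z\|\le5n\,|z|_\infty$ for every $z\in V$;
\item $\delta(\gamma)\le5n\,\|\gamma\|$ for every $\gamma\in\Gamma_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the finite set $S=\{\gamma\in\Gamma\mid\delta(\gamma)\le5\}$.
Given $\gamma\neq0$, cut a minimizing geodesic from~$x$ to~$x+\gamma$ into at most $\delta(\gamma)+1$ arcs of length at most~$1$, and replace each cut point by a nearest point of~$x+\Gamma$.
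By~\eqref{eq:delta}, this expresses~$\gamma$ as a sum of at most $\delta(\gamma)+1$ elements of~$S$.
In particular, $S$ spans~$V$.

Choose $e_1,\dots,e_n\in S$ maximizing $|\det(e_1,\dots,e_n)|$.
By Cramer's rule, the elements of~$S$ have sup-norm at most~$1$. Hence $|\gamma|_\infty\le\delta(\gamma)+1$ for every $\gamma\in\Gamma$.
Applying this to the multiples of~$\gamma$ gives the first inequality in~(2).
The second one holds because $\|e_i\|\le\delta(e_i)\le5$.
Similarly, $\delta(\gamma)\le5n\,|\gamma|_\infty$ on~$\Gamma_0$, which gives~(3).
Finally, (1) follows from Lemma~\ref{lem:sweep} applied to the~$e_i$.
\end{proof}

\begin{remark}
Such a cover does not exist for arbitrary complexes.
Take a bouquet of loops $a_0,\dots,a_k$ of length~$1$ and glue an equilateral triangle along each word $a_ia_ia_{i+1}^{-1}$.
The resulting complex has diameter at most~$2$, and its fundamental group is cyclic, generated by an element of stable norm at most~$2^{-k}$.
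A finite cover in which nonzero classes have stable norm at least~$1$ has degree at least~$2^k$, while its combinatorial balls of radius~$r$ contain at most $(2k+3)^r$ vertices. Its diameter is therefore unbounded as $k$ grows.
For this reason, we have proved what we need under the hypothesis~\eqref{eq:L}, and we do not rely on the general statements of~\cite{KS20}.
\end{remark}

\section{Displacement and stable norm}\label{sec:disp}

Using the balanced cover, we compare the distance of~$X$ with the stable norm, uniformly in the metric.

\medskip

We first recall the map used in~\cite{BI94}. Its construction does not involve~$L$.

\begin{definition}\label{def:F}
Fix a point $o\in X$. For a linear form~$p$ on~$V$ with $p\le\|\cdot\|$, set
\[
B_p(x)=\inf_{\gamma\in\Gamma}\big(d(o+\gamma,x)+p(\gamma)\big).
\]
By~\eqref{eq:delta}, this infimum is at least $-d(o,x)$.
The function~$B_p$ is $1$-Lipschitz, vanishes at~$o$ and satisfies $B_p(x+\gamma)=B_p(x)+p(\gamma)$.

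Let $K\subset V^*$ be the set of these linear forms. Let $|\cdot|$ be the Euclidean structure whose unit ball in~$V^*$ is the ellipsoid of least volume containing~$K$, and use it to identify $V^*$ with~$V$.
By John's theorem~\cite{Jo48}, there are finitely many unit vectors $p_i\in K$ and weights $\lambda_i>0$ such that
\begin{equation}\label{eq:john}
\sum_i\lambda_i\langle p_i,z\rangle\,p_i=z\quad\mbox{for every }z\in V,\qquad\sum_i\lambda_i=n .
\end{equation}
In particular, $\|z\|\le|z|\le\sqrt n\,\|z\|$. We define $F:X\to V$ by
\[
F(x)=\sum_i\lambda_i\,B_{p_i}(x)\,p_i .
\]
\end{definition}

\begin{lemma}\label{lem:F}
The map~$F$ is $\Gamma$-equivariant and $\sqrt n$-Lipschitz for~$|\cdot|$. Its differential, which descends to~$M$, satisfies
\[
\int_{UM}|dF(v)|^2\,d\mu(v)\le1 .
\]
\end{lemma}

\begin{proof}
Equivariance follows from~\eqref{eq:john}.
By~\eqref{eq:john} and the Cauchy--Schwarz inequality, we have $|\sum_i\lambda_it_ip_i|^2\le\sum_i\lambda_it_i^2$ for all reals~$t_i$.
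This gives the Lipschitz bound, and shows that $|dF(v)|^2\le\sum_i\lambda_i\,dB_{p_i}(v)^2$ almost everywhere.
The mean of $dB_{p_i}(v)^2$ over a unit tangent sphere is $\frac1n|\nabla B_{p_i}|^2\le\frac1n$, and the weights add up to~$n$.
\end{proof}

With a constant depending on~$M$, the next statement is D.~Burago's bounded distance theorem~\cite{Bu92}, see also~\cite{CS16}. The cutting argument below is his.

\begin{theorem}\label{theo:bd}
For all $x,y\in X$, we have
\[
\big|\,d(x,y)-\|F(y)-F(x)\|\,\big|\le C .
\]
In particular, $\delta(\gamma)\le\|\gamma\|+C$ for every $\gamma\in\Gamma$.
\end{theorem}

\begin{proof}
Let $\gamma\in\Gamma_0$ and let $\sigma:[0,\ell]\to X$ be a unit speed minimizing geodesic from~$o$ to~$o+2\gamma$.
For a point $\xi=(\xi_0,\dots,\xi_n)$ of the unit sphere~$S^n$, set $t_j=\ell\sum_{i<j}\xi_i^2$ and $\Delta_j=F(\sigma(t_{j+1}))-F(\sigma(t_j))$.
The map $\xi\mapsto\sum_j\operatorname{sign}(\xi_j)\,\Delta_j$ from~$S^n$ to~$V$ is continuous and odd, so it vanishes somewhere by the Borsuk--Ulam theorem.
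At such a point, the arcs $\sigma([t_j,t_{j+1}])$ fall into two families, in each of which the~$\Delta_j$ add up to~$\gamma$.
One of the families, indexed by a set~$J$, has total length at most $\ell/2\le\delta(2\gamma)/2$.

By Proposition~\ref{prop:cover}.(1), the endpoints of each arc lie within distance~$5n$ of $o+\Gamma_0$. We thus obtain elements $\beta_j\in\Gamma_0$ with
\[
\delta(\beta_j)\le t_{j+1}-t_j+C\qquad\mbox{and}\qquad|\beta_j-\Delta_j|\le C .
\]
The element $\gamma-\sum_{j\in J}\beta_j$ of~$\Gamma_0$ has norm at most~$C$. By Proposition~\ref{prop:cover}.(3), its maximal displacement is also at most~$C$.
Therefore,
\[
\delta(\gamma)\le\tfrac12\,\delta(2\gamma)+C .
\]
Iterating this inequality yields $\delta(\gamma)\le\|\gamma\|+C$ on~$\Gamma_0$.
Together with~\eqref{eq:delta}, this proves the theorem when $x$ and~$y$ belong to $o+\Gamma_0$.
The general case follows, since this orbit is $5n$-dense and $F$ is $\sqrt n$-Lipschitz.
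\end{proof}

For classes of moderate length, the additive error can be made small.
The argument is a finite-range version of H.~Busemann's proof that displacement functions are constant on tori without conjugate points~\cite{Bus55}.

\begin{proposition}\label{prop:bus}
If $\gamma\in\Gamma$ satisfies $\delta(\gamma)\le L$, then $\delta(\gamma)\le\big(1+\frac CL\big)\|\gamma\|$.
\end{proposition}

\begin{proof}
Assume that $\gamma\ne0$. The function $x\mapsto d(x,x+\gamma)$ is then smooth.
Let $x$ be a point where it attains its maximum.
By the first variation formula, the segments $[x-\gamma,x]$ and $[x,x+\gamma]$ have the same direction at~$x$. The translates of $[x,x+\gamma]$ by the multiples of~$\gamma$ thus form a geodesic.
Let $k=\lfloor L/\delta(\gamma)\rfloor$, so that $L/2\le k\,\delta(\gamma)\le L$.
This geodesic is minimizing between $x$ and $x+k\gamma$, and Theorem~\ref{theo:bd} gives
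\[
k\,\delta(\gamma)=d(x,x+k\gamma)\le k\,\|\gamma\|+C .
\]
Hence $\delta(\gamma)\le\|\gamma\|+2C\,\delta(\gamma)/L$, and the result follows as $L$ is large.
\end{proof}

\section{Liouville measure and Euclidean norms}\label{sec:liouville}

We now average over the geodesics of length~$L$, following~\cite{BI94}. We deduce that the stable norm is almost Euclidean and that the functions~$B_p$ are almost linear in a mean square sense.

\medskip

Denote by~$\phi^t$ the geodesic flow, which preserves~$\mu$, and by~$\sigma_v$ a lift to~$X$ of the geodesic with initial velocity $v\in UM$.
By Fubini's theorem, a given Lipschitz function is differentiable at~$\sigma_v(t)$ for almost every pair~$(v,t)$. Its increments along almost every geodesic are therefore computed by integrating its differential.

Let $(v,t)$ be uniformly distributed in $UM\times[0,L]$, and write~$\E$ for the expectation. The vector $w=\phi^tv$ has law~$\mu$.
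For a bounded measurable function~$Y$ on~$UM$ with time average $\bar Y(v)=\frac1L\int_0^LY(\phi^tv)\,dt$, we have
\begin{equation}\label{eq:var}
\E\,|Y(w)-\bar Y(v)|^2=\E\,|Y|^2-\E\,|\bar Y|^2 .
\end{equation}
We apply this to $Z(v)=dF(v)$, whose time average is
\[
R(v)=\frac1L\big(F(\sigma_v(L))-F(\sigma_v(0))\big).
\]

\begin{lemma}\label{lem:mean}
There is a measurable family of linear isometries $O_x:T_xM\to V$ such that the map $\Theta:UM\to V$ given by $\Theta(v)=O_x(v)$ for $v\in U_xM$ has the following property.
The four quantities
\[
\E\,|Z(w)-R(v)|^2,\qquad\E\big(|R|-\|R\|\big),\qquad\E\,|Z-\Theta|^2,\qquad\E\,|Z(\phi^sv)-\Theta(v)|^2
\]
are at most~$C/L$, for every $s\in[0,L/2]$.
\end{lemma}

\begin{proof}
Geodesics of length~$L$ are minimizing, so $|R|\ge\|R\|\ge1-C/L$ by Theorem~\ref{theo:bd}.
On the other hand, $\E|R|\le\E|Z|$ and $\E|Z|^2\le1$ by Lemma~\ref{lem:F}.
The first two estimates follow from these inequalities and~\eqref{eq:var}. We also get
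\[
\E\,(|Z|-1)^2\le2-2\,\E|R|\le C/L .
\]

Write the polar decomposition $dF_x=O_xP_x$, where $P_x$ is symmetric with eigenvalues in~$[0,\sqrt n]$.
Since all norms on the space of quadratic forms are equivalent,
\[
\|P_x-I\|_{\rm HS}^2\le\|P_x^2-I\|_{\rm HS}^2\le C\int_{U_xM}\big(|P_xv|^2-1\big)^2dv\le C\int_{U_xM}\big(|P_xv|-1\big)^2dv .
\]
Integrating over~$M$ gives the third estimate.

Finally, the invariance of~$\mu$ shows that
\[
\E\,|Z(\phi^sv)-Z(v)|^2=\frac2L\int_0^{L/2}\E\,|Z(\phi^{s+\tau}v)-Z(\phi^\tau v)|^2\,d\tau\le8\,\E\,|Z(w)-R(v)|^2 .
\]
Combined with the first and third estimates, this yields the fourth one.
\end{proof}

Observe that $\Theta(w)$ is uniformly distributed on the Euclidean unit sphere of~$V$, and that
\begin{equation}\label{eq:RTheta}
\E\,|R(v)-\Theta(w)|^2\le C/L .
\end{equation}

\begin{proposition}\label{prop:eucl}
There is a constant $C_1\ge1$, depending only on~$n$, such that $a=C_1L^{-1/n}$ satisfies
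\[
(1-a)\,|z|\le\|z\|\le|z|\qquad\mbox{for every }z\in V.
\]
\end{proposition}

\begin{proof}
Let $u$ minimize $\|\cdot\|$ on the Euclidean unit sphere and write $\|u\|=1-a_0$. We can assume that $a_0>0$.
The function $z\mapsto|z-\frac u2|+\frac12-|z|$ is smooth for $|z-u|\le\frac14$, and it vanishes at~$u$ together with its differential.
Since $\|z\|\le\frac{1-a_0}2+|z-\frac u2|$, we obtain
\[
|z|-\|z\|\ge\frac{a_0}2-C\,|z-u|^2\ge\frac{a_0}4\qquad\mbox{whenever }|z-u|\le2c_0\sqrt{a_0},
\]
for some small constant $c_0>0$.
The event $|\Theta(w)-u|\le c_0\sqrt{a_0}$ has probability at least $c\,a_0^{(n-1)/2}$.
By~\eqref{eq:RTheta}, the event $|R(v)-\Theta(w)|>c_0\sqrt{a_0}$ has probability at most $C/(La_0)$.
As $|R|-\|R\|$ is nonnegative, Lemma~\ref{lem:mean} gives
\[
\frac CL\ge\frac{a_0}4\Big(c\,a_0^{(n-1)/2}-\frac C{La_0}\Big).
\]
Hence $a_0\le CL^{-2/(n+1)}\le CL^{-1/n}$.
\end{proof}

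\begin{definition}
For every Euclidean unit vector~$u$, the vector $(1-a)u$ belongs to~$K$ by Proposition~\ref{prop:eucl}. We set
\[
b_u=B_{(1-a)u}\qquad\mbox{and}\qquad f_u=b_u-(1-a)\langle u,F\rangle .
\]
The function~$f_u$ measures how far $b_u$ is from being linear in the coordinates~$F$.
It is $\Gamma$-invariant, $C$-Lipschitz and vanishes at~$o$. In particular, $|f_u|\le C$.
\end{definition}

\begin{lemma}\label{lem:fu}
For every unit vector~$u$, we have $\E\,|df_u(v)|^2\le C\,a$.
\end{lemma}

\begin{proof}
Let $Y(v)=db_u(v)$. Since $b_u$ is $1$-Lipschitz, $\E\,Y^2\le\frac1n$.
Since $f_u$ is bounded,
\[
\big|\bar Y-(1-a)\langle u,R\rangle\big|\le C/L .
\]
We have $\E\langle u,\Theta\rangle^2=\frac1n$ and $L^{-1/2}\le a$. It follows from~\eqref{eq:RTheta} that $\E\,\bar Y^2\ge\frac1n-Ca$.
By~\eqref{eq:var}, we get $\E\,|Y(w)-\bar Y(v)|^2\le Ca$.
Now,
\[
|df_u(w)|\le|Y(w)-\bar Y(v)|+|R(v)-Z(w)|+C/L,
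\]
and we conclude with Lemma~\ref{lem:mean}.
\end{proof}

Let us deal at this point with the measure of the minimal geodesics.

\begin{proof}[Proof of Theorem~\ref{theo:measure}]
We do not assume~\eqref{eq:L} here. We use the Euclidean norm of Definition~\ref{def:F}.
The components of~$d\mathcal A$ and~$dF$ are cohomologous, and harmonic forms minimize the $L^2$-norm in their class. Lemma~\ref{lem:F} thus gives $\int_{UM}|d\mathcal A|^2d\mu\le1$.

The lift of~$\mathcal A$ to~$X$ is equivariant. By the bounded distance theorem~\cite{Bu92} and the inequality $|\cdot|\ge\|\cdot\|$, there is a constant~$C_M$ such that
\[
\int_0^\ell|d\mathcal A(\phi^tv)|\,dt\ge\ell-C_M
\]
for all $v\in\mathcal M$ and $\ell>0$.
Integrating over the invariant set~$\mathcal M$ and letting $\ell$ tend to infinity, we obtain $\int_{UM}|d\mathcal A|\,d\mu\ge\mu(\mathcal M)$.
Therefore,
\[
\int_{UM}(|d\mathcal A|-1)^2\,d\mu\le2-2\,\mu(\mathcal M).
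\]
If the left-hand side vanishes, the smooth map~$\mathcal A$ is a local isometry to a flat torus, and $M$ is flat.
\end{proof}

\section{Calibrations and distances}\label{sec:final}

In this last section, we turn the mean square estimates into pointwise ones and derive the main theorem.

\medskip

Set $\eta=L^{-1/(3n^2)}$, so that $a=C_1\eta^{3n}\le C_1\eta^6$ and $1/L\le\eta^{12}$.
Fix an $\eta^2$-dense subset~$\mathcal N$ of the Euclidean unit sphere of~$V$ with at most $C\eta^{-2(n-1)}$ elements.

\begin{definition}
The \emph{defect} of a pair of points of~$X$ in the direction of a unit vector~$u$ is
\[
D_u(x,y)=d(x,y)-b_u(y)+b_u(x).
\]
It is nonnegative, satisfies the triangle inequality and is additive along minimizing segments.
In particular, the defect of a subsegment does not exceed that of the whole segment.
\end{definition}

Let $0<t\le\eta^{-3}$ and let $\gamma\in\Gamma$ satisfy $|\gamma-tu|\le t/2$.
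Then $\delta(\gamma)\le L$ by Theorem~\ref{theo:bd}, and $|\gamma|-\langle u,\gamma\rangle\le|\gamma-tu|^2/t$.
By Proposition~\ref{prop:bus}, every $x\in X$ satisfies
\begin{equation}\label{eq:defect}
D_u(x,x+\gamma)\le\Big(1+\frac CL\Big)|\gamma|-(1-a)\langle u,\gamma\rangle\le\frac{|\gamma-tu|^2}t+C\eta .
\end{equation}

We first show that any two orbits are connected at small cost in any prescribed direction.

\begin{lemma}\label{lem:connect}
For every unit vector~$u$ and all $x,y\in X$, there is a point $y'\in y+\Gamma$ such that
\[
d(x,y')\le C/\eta\qquad\mbox{and}\qquad D_u(x,y')\le C\eta .
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cover}.(2), we have $|e_i|\le C$, and there is $\beta\in\Gamma_0$ with $|\beta-u/\eta|\le C$.
The vectors $\beta,\beta+e_1,\dots,\beta+e_n$ span~$V$. Choose linearly independent vectors $\gamma_1,\dots,\gamma_n$ among them.
We have $\delta(\gamma_i)\le C/\eta\le L$. Moreover, $D_u(z,z+\gamma_i)\le C\eta$ for every $z\in X$, by~\eqref{eq:defect} with $t=1/\eta$.

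Let $x_0,\dots,x_n$ be the points given by Lemma~\ref{lem:sweep}.
Each $[x_{i-1},x_i]$ is a subsegment of $[x_{i-1},x_{i-1}+\gamma_i]$, so its length is at most~$C/\eta$ and its defect is at most~$C\eta$.
The point $y'=x_n$ is as required.
\end{proof}

It follows that the functions~$b_u$ almost determine the distance.

\begin{proposition}\label{prop:calib}
If $d(x,y)\le\eta^{-3}$, there is $u\in\mathcal N$ such that $D_u(x,y)\le C\eta$.
\end{proposition}

\begin{proof}
Extend $[x,y]$ beyond~$y$ to a geodesic segment of length $t=\eta^{-3}$, ending at a point~$z$. This segment is minimizing by~\eqref{eq:L}.
By Theorem~\ref{theo:bd} and Proposition~\ref{prop:eucl}, the Euclidean norm of $F(z)-F(x)$ differs from~$t$ by at most~$C$.
Hence there is $u\in\mathcal N$ with
\[
|F(z)-F(x)-tu|\le C+\eta^2t\le C/\eta .
\]
Lemma~\ref{lem:connect} provides $\gamma\in\Gamma$ such that the point $z'=z-\gamma$ satisfies $d(x,z')\le C/\eta$ and $D_u(x,z')\le C\eta$.
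As $F$ is equivariant and $\sqrt n$-Lipschitz,
\[
|\gamma-tu|\le|F(z)-F(x)-tu|+|F(z')-F(x)|\le C/\eta .
\]
By~\eqref{eq:defect}, we have $D_u(z',z)\le C\eta^{-2}/t+C\eta\le C\eta$.
Therefore,
\[
D_u(x,y)\le D_u(x,z)\le D_u(x,z')+D_u(z',z)\le C\eta .\qedhere
\]
\end{proof}

The next step replaces the Poincar\'e inequality that a lower curvature bound would provide.

\begin{proposition}\label{prop:linear}
For every $u\in\mathcal N$, we have $\osc f_u\le C\eta$.
\end{proposition}

\begin{proof}
We first find a set on which all the~$f_u$ are almost constant and whose image under~$F$ is almost dense.
Choose $1\le r\le C$ such that every point of~$V$ lies within Euclidean distance~$r$ of~$\Gamma_0$. For $v\in UM$, set
\[
H(v)=\int_0^r\Big(|Z(\phi^sv)-\Theta(v)|^2+\sum_{u\in\mathcal N}|df_u(\phi^sv)|^2\Big)\,ds .
\]
By Lemmas~\ref{lem:mean} and~\ref{lem:fu},
\[
\E\,H\le C\Big(\frac1L+\eta^{-2(n-1)}\,a\Big)\le C\eta^{n+2}.
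\]
There is therefore a point $x_*\in X$ such that the mean of~$H$ over the unit sphere at~$x_*$ is at most~$C\eta^{n+2}$.
We can also require that the increments of $F$ and of the~$f_u$ along almost every geodesic issued from~$x_*$ be given by the integrals of their differentials.
Call a unit vector~$v$ at~$x_*$ \emph{good} if its geodesic has this property and $H(v)\le\eta^2/r$.
The other vectors form a set of measure at most~$C\eta^n$, so the good ones are $C\eta$-dense in the sphere.

If $v$ is good and $0\le s\le r$, the Cauchy--Schwarz inequality gives
\[
|F(\sigma_v(s))-F(x_*)-s\,\Theta(v)|\le\eta\qquad\mbox{and}\qquad|f_u(\sigma_v(s))-f_u(x_*)|\le\eta
\]
for every $u\in\mathcal N$, where $\sigma_v(0)=x_*$.
Consider the $\Gamma$-invariant set
\[
W=\{y\in X\mid|f_u(y)-f_u(x_*)|\le\eta\mbox{ for every }u\in\mathcal N\}.
\]
Since $\Theta$ is an isometry on the unit sphere at~$x_*$, every point of the ball of radius~$r$ around~$F(x_*)$ is within~$C\eta$ of~$F(W)$.
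By equivariance, $F(W)$ is $C\eta$-dense in~$V$.

\medskip

Next, let $y,y'\in W$ with $|F(y')-F(y)|\le1$.
By Theorem~\ref{theo:bd}, we have $d(y,y')\le C\le\eta^{-3}$. Proposition~\ref{prop:calib} then gives $u\in\mathcal N$ such that
\begin{equation}\label{eq:W}
d(y,y')\le b_u(y')-b_u(y)+C\eta\le|F(y')-F(y)|+C\eta ,
\end{equation}
where the second inequality follows from the definition of~$W$.

\medskip

Finally, we show that $W$ is $C\eta$-dense in~$X$.
Take the barycentric subdivision of a $\Gamma_0$-invariant grid in~$V$ whose cells have diameter at most~$\eta$. Order the vertices of each simplex by the dimension of the corresponding cells.
Assign to each vertex~$z$, in a $\Gamma_0$-equivariant way, a point $s(z)\in W$ with $|F(s(z))-z|\le C\eta$.
By~\eqref{eq:W}, adjacent vertices are sent to points at distance at most~$C\eta$.

Extend~$s$ to the simplices by induction on their dimension, as follows.
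If $z_0$ is the first vertex of a simplex and $z$ lies in the opposite face, map the segment from~$z_0$ to~$z$ onto $[s(z_0),s(z)]$ at constant speed.
The image of a $k$-simplex stays within $kC\eta\le L$ of~$s(z_0)$. The extension is thus well defined, continuous and compatible with the faces.
We obtain a continuous $\Gamma_0$-equivariant map $s:V\to X$ whose image lies in the $C\eta$-neighborhood of~$W$.
By Lemma~\ref{lem:onto}, this image is the whole of~$X$.
As the functions~$f_u$ are $C$-Lipschitz, the proposition follows.
\end{proof}

We are now in a position to prove the main theorem, in the following more precise form.

\begin{theorem}\label{theo:final}
Let $n\ge2$. There are constants $L_n$ and~$C_n$ with the following property.
Let $M$ be a closed Riemannian $n$-manifold of diameter~$1$ with fundamental group $\Gamma\simeq\Z^n$, and let $X$ be its universal cover.
Suppose that $L_n\le L<\inj X$ and set $\eta=L^{-1/(3n^2)}$.
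Then the equivariant map $F:X\to V$ satisfies
\begin{equation}\label{eq:final}
\big|\,d(x,y)-|F(y)-F(x)|\,\big|\le C_n\,\eta\qquad\mbox{whenever }d(x,y)\le\eta^{-3}.
\end{equation}
It induces a map from~$M$ onto the flat torus~$V/\Gamma$ which changes distances by at most~$C_n\eta$.
\end{theorem}

\begin{proof}
Let $d(x,y)\le\eta^{-3}$ and $z=F(y)-F(x)$, so that $|z|\le\sqrt n\,\eta^{-3}$.
By Propositions~\ref{prop:calib} and~\ref{prop:linear}, the distance $d(x,y)$ differs by at most~$C\eta$ from
\[
\max_{u\in\mathcal N}\big(b_u(y)-b_u(x)\big),\qquad\mbox{hence from}\qquad(1-a)\max_{u\in\mathcal N}\langle u,z\rangle .
\]
The last quantity lies between $(1-a-\eta^4)\,|z|$ and~$|z|$, because $\mathcal N$ is $\eta^2$-dense. This proves~\eqref{eq:final}.

The induced map is onto by Lemma~\ref{lem:onto}.
Given two points of~$M$, apply~\eqref{eq:final} to lifts realizing their distance, which is at most~$1$. This shows that the induced map increases distances by at most~$C\eta$.
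Conversely, choose lifts $x,y$ such that $|F(y)-F(x)|$ is the distance between their images in~$V/\Gamma$. This distance is at most $1+C\eta$, so $d(x,y)\le C\le\eta^{-3}$ by Theorem~\ref{theo:bd}, and \eqref{eq:final} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Normalize the diameter to be~$1$.
If $\inj\tilde M\le L_n$, any flat torus of diameter at most~$1$ will do, provided that $C_n\ge L_n^{\alpha_n}$.
Otherwise, neither $F$ nor the Euclidean norm depends on~$L$, and we can let $L$ tend to~$\inj\tilde M$ in Theorem~\ref{theo:final}.
The map $M\to V/\Gamma$ induces an isomorphism between the fundamental groups of two tori, so it is a homotopy equivalence.
\end{proof}

\begin{corollary}\label{coro:flat}
Theorem~\ref{theo:main} holds for every closed Riemannian $n$-manifold which is homotopy equivalent to a flat manifold, with $M_0$ a closed flat manifold.
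\end{corollary}

\begin{proof}
By Bieberbach's theorems, $G=\pi_1(M)$ has a normal subgroup $\Gamma\simeq\Z^n$ of index at most~$C$, and $G$ acts freely and properly on~$V$ by affine maps extending the translations of~$\Gamma$.
The cover $X/\Gamma$ has diameter at most $C\diam M$. We normalize this cover to have diameter~$1$, and we can assume as above that \eqref{eq:L} holds.
The linear part of the action of~$G$ is given by conjugation on~$\Gamma$. It preserves the stable norm, hence also~$|\cdot|$ by the uniqueness of the minimal ellipsoid.

For $g\in G$, the map $F_g=g^{-1}\circ F\circ g$ is $\Gamma$-equivariant, satisfies~\eqref{eq:final} and depends only on the class of~$g$ modulo~$\Gamma$.
Let $d(x,y)\le1$, and set $z=F(y)-F(x)$ and $z'=F_g(y)-F_g(x)$.
Applying~\eqref{eq:final} to $x$ and $y+\gamma$ gives
\[
\big|\,|z+\gamma|^2-|z'+\gamma|^2\,\big|\le C\eta\qquad\mbox{for }\gamma\in\{0,e_1,\dots,e_n\}.
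\]
Hence $|\langle z-z',e_i\rangle|\le C\eta$ for every~$i$, and $|z-z'|\le C\eta$ by Proposition~\ref{prop:cover}.(2).
The $\Gamma$-invariant map $F-F_g$ is thus constant up to an error~$C\eta$.
Consequently, the average of the~$F_g$ over~$G/\Gamma$ still satisfies~\eqref{eq:final}, with a larger constant, and it is $G$-equivariant.
It induces a homotopy equivalence $M\to V/G$, whose distortion is estimated as in Theorem~\ref{theo:final}.
\end{proof}

\begin{remark}\label{rem:exp}
The error in~\eqref{eq:final} cannot decay faster than~$L^{-2}$.
Consider the metric $dx^2+(1+h\cos x)^2dy^2$ on $\R^2/(2\pi\Z)^2$, where $h>0$ is small.
Its curvature is at most~$2h$. By Klingenberg's lemma, the Gauss--Bonnet formula and the isoperimetric inequality, its universal cover has injectivity radius at least~$c\,h^{-1/2}$.
The displacement of $\gamma=(0,2\pi)$ equals $2\pi(1+h)$ on the line $x=0$ and $2\pi(1-h)$ on the line $x=\pi$, whereas $|F(\,\cdot+\gamma)-F|$ is constant.
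We do not know the optimal exponent.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bi15} M.~Bialy, \emph{Effective bounds in E.~Hopf rigidity for billiards and geodesic flows}, Comment. Math. Helv. 90 (2015), 139--153.

\bibitem{Bu92} D.~Burago, \emph{Periodic metrics}, in: Representation theory and dynamical systems, Adv. Soviet Math. 9, Amer. Math. Soc., 1992, 205--210.

\bibitem{BI94} D.~Burago and S.~Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. 4 (1994), 259--269.

\bibitem{Bus55} H.~Busemann, \emph{The geometry of geodesics}, Academic Press, 1955.

\bibitem{CS16} F.~Cerocchi and A.~Sambusetti, \emph{Quantitative bounded distance theorem and Margulis' lemma for $\Z^n$-actions, with applications to homology}, Groups Geom. Dyn. 10 (2016), 1227--1247.

\bibitem{Co97} T.~Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997), 477--501.

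\bibitem{FY91} K.~Fukaya and T.~Yamaguchi, \emph{Almost nonpositively curved manifolds}, J. Differential Geom. 33 (1991), 67--90.

\bibitem{HKMPR} S.~Honda, C.~Ketterer, I.~Mondello, R.~Perales and C.~Rigoni, \emph{Gromov--Hausdorff stability of tori under Ricci and integral scalar curvature bounds}, Nonlinear Anal. 249 (2024).

\bibitem{Ho48} E.~Hopf, \emph{Closed surfaces without conjugate points}, Proc. Nat. Acad. Sci. U.S.A. 34 (1948), 47--51.

\bibitem{Jo48} F.~John, \emph{Extremum problems with inequalities as subsidiary conditions}, in: Studies and essays presented to R.~Courant, Interscience, 1948, 187--204.

\bibitem{KS20} B.~Kloeckner and S.~Sabourau, \emph{Mixed sectional-Ricci curvature obstructions on tori}, J. Topol. Anal. 12 (2020), 713--734.

\end{thebibliography}

\end{document}
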